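\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\Tr}{\operatorname{Tr}}
\begin{document}

\title{Gaussian fluctuations of general linear statistics\\
in the single ring theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the central limit theorem for linear statistics of the
eigenvalues of $X=UTV$, where $U,V$ are independent Haar unitary matrices
and $T$ is deterministic. Such a theorem was known for analytic test
functions. We treat all functions with finite Dirichlet integral, and also
every mesoscopic scale inside the ring. The singular values need only have
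a non-degenerate limiting distribution, together with absence of outlying
eigenvalues when the test function can detect them. The limit is the
Gaussian free field with an explicit correction to its radial part. The
proof rests on a bound for the variance by the Dirichlet integral, with
constants independent of the dimension and of $T$.
\end{abstract}

\section{Introduction}

Szeg\H{o}'s strong limit theorem describes large Toeplitz determinants with
a smooth symbol $e^f$. Such a determinant is an average over the eigenvalues
$z_1,\dots,z_N$ of a Haar unitary matrix, so the theorem has a probabilistic
reading \cite{Jo}: the linear statistic
\[
L(f)=\sum_{j=1}^N f(z_j),
\]
centred but not rescaled, is asymptotically Gaussian. Its variance is found
by extending $f$ to a bounded harmonic function on both sides of the unit
circle and computing the Dirichlet integral
\begin{equation}\label{dir}
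\D(f)=\frac1{4\pi}\int_\C|\nabla f|^2\,d^2z
=\sum_{p\in\mathbb Z}\int_\R\Big(|f_p'(x)|^2+\frac{p^2}4|f_p(x)|^2\Big)dx .
\end{equation}
Here and below $z=e^{x/2+i\theta}$ and $f=\sum_pf_p(x)e^{ip\theta}$. We call
$f_0$ the radial part of $f$ and $f-f_0$ its angular part.

One may ask what survives when the singular values, instead of all being
$1$, are prescribed arbitrarily. Let $z_1,\dots,z_N$ from now on be the
eigenvalues of
\[
X=UTV,
\]
with $U,V$ independent Haar unitary and $T$ deterministic and invertible.
Let $a_1,\dots,a_N$ be the eigenvalues of $A=T^*T$, and $\mu_N$ their
empirical measure. For the limit theorems we assume:
\begin{itemize}
\item[(A)] $\mu_N$ converges weakly to a probability measure $\mu$ on
$[0,\infty)$ which is not a point mass.
\end{itemize}
For $t>0$ put
\begin{equation}\label{param}
\alpha(t)=\int\frac{a\,d\mu(a)}{a+t},\qquad
e^x=\frac{t\,\alpha(t)}{1-\alpha(t)}
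=\Big(\int\frac{d\mu(a)}{a+t}\Big)^{-1}-t .
\end{equation}
The Cauchy--Schwarz inequality gives $dx/dt>0$. Hence $x$ runs over the
interval $I=(x_-,x_+)$, where $e^{x_+}=\int a\,d\mu$ and
$e^{-x_-}=\int a^{-1}d\mu$; either endpoint may be infinite. Write $t_x$ for
the inverse function, $\alpha_x=\alpha(t_x)$ and
$\varrho(x)=-d\alpha_x/dx>0$. The single ring theorem
\cite{FZ,HL,GKZ,RuV} states that the eigenvalues fill the ring
$\{z:x\in I\}$ according to the measure
\[
d\nu=\varrho(x)\,dx\,\frac{d\theta}{2\pi},
\]
apart from a mass $\mu(\{0\})$ at the origin. Local versions are due to
Benaych-Georges \cite{BG} and to Bao, Erd\H{o}s and Schnelli \cite{BES}.
The latter bounds the fluctuations of smooth statistics in the bulk by
$N^\epsilon$.

The law of the fluctuations was studied by Benaych-Georges and Rochet
\cite{BGR}. They proved a central limit theorem for functions analytic near
the ring, whose statistics reduce to traces of powers of $X$, and left
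non-analytic functions as a harder problem. To our knowledge it has remained
open. An analytic function is determined by its boundary values, so such
statistics do not describe the noise inside the ring.

We solve this problem here. Test functions are real and belong to
$H^1_{\rm loc}(\C\setminus\{0\})$. The first result holds at finite $N$.

\begin{theorem}\label{T1}
For every $N\ge2$, every positive definite non-scalar $A$ and every $f$ with
$\D(f)<\infty$,
\begin{equation}\label{main1}
\Var L(f)\le \D(f-f_0)+5\,\D(f_0)\le5\,\D(f).
\end{equation}
\end{theorem}

To state the limit, let $f^H$ equal $f$ on the ring and be its bounded
harmonic extension outside. Thus $f^H_p(x)=f_p(x_\pm)e^{-|p||x-x_\pm|/2}$
beyond a finite endpoint $x_\pm$. Define a smooth function on $I\times I$ by
\begin{equation}\label{Gamma}
\Gamma(x,y)=\log\frac{t_x-t_y}{\alpha_x^{-1}-\alpha_y^{-1}} .
\end{equation}
A single outlying eigenvalue can change $L(f)$ by order one, so we shall
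use the condition
\begin{itemize}
\item[(B)] for each $\epsilon>0$, with probability tending to one,
$x_--\epsilon<\log|z_j|^2<x_++\epsilon$ for all $j$.
\end{itemize}
It is void at an infinite endpoint. It holds at $x_+$ if $\|T\|$ is bounded,
and at $x_-$ if $\|T^{-1}\|$ is bounded (see \cite{GZ,BG2} and the end of
section 4).

\begin{theorem}\label{T2}
Assume {\rm(A)} and {\rm(B)}, and let $\D(f)<\infty$. Then $L(f)-\E L(f)$
converges in law to a centred Gaussian variable with variance
\begin{equation}\label{main2}
\sigma^2(f)=\D(f^H)+\iint_{I\times I}f_0'(x)f_0'(y)\,
\partial_x\partial_y\Gamma(x,y)\,dx\,dy .
\end{equation}
The double integral, first defined for $f_0'$ with compact support in $I$,
is a bounded quadratic form on $L^2(I)$ and is extended by continuity.
If $f=f^H$, condition {\rm(B)} is not needed.
\end{theorem}

\begin{theorem}\label{T3}
Assume {\rm(A)}. Let $z_0$ lie in the open ring, let $\delta\to0$ with
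$\delta\sqrt N\to\infty$, and let $f\in H^1(\C)$ have compact support. Then
$\sum_jf((z_j-z_0)/\delta)$, minus its mean, converges in law to a centred
Gaussian variable with variance $\D(f)$.
\end{theorem}

\begin{corollary}\label{C4}
Assume {\rm(A)}. On the open ring, $\log|\det(z-X)|$ minus its mean
converges in law in $H^{-s}_{\rm loc}$, for every $s>0$, to the centred
Gaussian field with covariance
\begin{equation}\label{field}
-\tfrac12\log|z-z'|+\tfrac14\,\Gamma(\log|z|^2,\log|z'|^2).
\end{equation}
\end{corollary}

Theorems of this type are known for the Ginibre ensemble (Rider and Vir\'ag
\cite{RV}), for normal matrices and Coulomb gases \cite{AHM,LS,BBNY}, and for
matrices with independent entries (Cipolloni, Erd\H{o}s and Schr\"oder
\cite{CES,CES2}). Their proofs use a determinantal kernel, a one-body
confining potential, or independence of the entries. Our model has none of
these.

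Our first step resembles the method by which Fyodorov and Strahov \cite{FS}
averaged ratios of characteristic polynomials of Hermitian matrices. They
separate a few variables in a Schur alternant, use the symmetry of the
measure to identify the resulting terms, and arrive at a small determinant
built from Cauchy transforms. We work with two alternants. The
one in the singular values gives a small determinant, from which we obtain
negative dependence and control of the radial part. The one in the
eigenvalues gives an exact formula for the variance of the angular part.

The constant $1$ in the first term of (\ref{main1}) is sharp, and this is
what yields Gaussian limits. Integration by parts in the angles gives a
lower bound for the variance, of Cram\'er--Rao type. The two bounds meet as
$N\to\infty$, which forces Stein's characterization of the normal law.
Integration by parts along a vector field is the Ward identity of
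\cite{Jo,AHM}; for Stein's method in log-gases see \cite{LLW}.

Section 2 contains the algebraic identities, and section 3 works out their
simplest case. Theorem \ref{T1} is derived in section 4. Section 5 treats
the asymptotics of radial statistics, and section 6 completes the proofs of
Theorems \ref{T2} and \ref{T3}. In section 7 we prove the corollary and
compare it with the Gaussian case.

\section{Moments of pivots as a ratio of determinants}

We may take $A$ diagonal. Let $H_n$ be the upper left $n\times n$ corner of
$X^*X=V^*AV$, with $\det H_0=1$, and define the pivots
\[
d_n=e^{\xi_n}=\det H_n/\det H_{n-1},\qquad 1\le n\le N .
\]
They lie between the extreme eigenvalues of $A$, and
$\sum_n\xi_n=\log\det A$ is not random. With $\Delta$ the Vandermonde
determinant, the Gelfand--Naimark integral \cite{GN} reads
\begin{equation}\label{GN}
\E\prod_{n=1}^Nd_n^{\,p_n+n}=\frac{\det(a_j^{p_n})}{\det(a_j^{-n})}\;
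\frac{\Delta(-1,\dots,-N)}{\Delta(p_1,\dots,p_N)},\qquad p\in\C^N .
\end{equation}
The right side is symmetric in $p$. Therefore the measure
\begin{equation}\label{kappa}
\kappa(dx)=e^{\sum_n(n-N)x_n}\,\Prob(\xi\in dx)
\end{equation}
is invariant under permutations of the coordinates.

By a result of Kieburg and K\"osters \cite{KK}, the eigenvalues
$z_j=e^{x_j/2+i\theta_j}$, listed in random order, have the law
\begin{equation}\label{law}
\frac1{N!}\,|\Delta(z)|^2\,\kappa(dx)\prod_j\frac{d\theta_j}{2\pi}.
\end{equation}
We recall the reason. Suppose first that $X$ has a bi-unitarily invariant
density with compact support in $GL_N(\C)$. Let $W$ be its integral over the
upper triangular matrices with diagonal $z$; it depends only on $x$. The
Schur decomposition gives the eigenvalue law
$c|\Delta(z)|^2We^{\sum x_j}dx\,d\theta$. The QR decomposition gives the law
$c'We^{\sum(N-n+1)x_n}dx$ for $\xi$. These two facts give (\ref{law}), whose
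constant is fixed by integrating over the angles. Both sides depend
continuously on the singular values, so the formula persists when these are
deterministic.

Now expand $\overline{\Delta(z)}$ in (\ref{law}) over permutations. Against
a symmetric function $\Psi$ all $N!$ terms contribute equally. Thus
\begin{equation}\label{split}
\E\,\Psi(z_1,\dots,z_N)
=\E\Big[\Psi(\hat z)\,\det\big(\hat z_m^{\,m-n}\big)_{m,n=1}^N\Big],
\qquad \hat z_m=e^{\xi_m/2+i\theta_m},
\end{equation}
where on the right the angles are uniform and independent of each other and
of $\xi$. If $\Psi$ depends only on the moduli, only the identity
permutation survives. So the sets $\{|z_j|^2\}$ and $\{d_n\}$ have the same
law, as in Kostlan's theorem \cite{Ko} for Gaussian matrices.

We turn to the alternant in (\ref{GN}). Put $M_n(s)=\E\,d_n^s$. For distinct
indices $n_1,\dots,n_k$ the following identity holds:
\begin{equation}\label{det}
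\E\prod_{l=1}^kd_{n_l}^{\,p_l+n_l}
=\det\left[\frac{M_{n_i}(p_l+n_i)}{p_l+n_i}\right]_{i,l=1}^k\Bigg/
\det\left[\frac1{p_l+n_i}\right]_{i,l=1}^k .
\end{equation}
(Related reductions of spherical functions are used in \cite{GS}.) To prove
it we may assume that the $a_j$ are distinct. Let $c_n(p)$ be the
coefficient of $y^{N-n}$ in the polynomial of degree less than $N$ which
interpolates $y^{N+p}$ at $a_1,\dots,a_N$. Then
\[
a_j^p=\sum_nc_n(p)\,a_j^{-n},\qquad
p^r=\sum_n\ell_n(p)(-n)^r\quad(0\le r<N),
\]
where $\ell_n(p)=\prod_{i\ne n}(p+i)/(i-n)$. In (\ref{GN}) put the exponent
$p_l$ in position $n_l$, and the exponent $-n$ in every other position $n$.
By multilinearity the right side becomes
\[
\det[c_{n_i}(p_l)]\big/\det[\ell_{n_i}(p_l)] .
\]
The case $k=1$ says that $c_n(p)=\ell_n(p)M_n(p+n)$. Finally, $\ell_n(p)$ is
$1/(p+n)$ times a function of $n$ times a function of $p$. These two factors
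cancel in the ratio, and (\ref{det}) follows.

\section{Integral representations for a single pivot}

In this section $a_1<\dots<a_N$. We show that $\xi_n$ has a density $g_n$
and that
\begin{equation}\label{mom}
M_n(s)M_n(-s)\le\pi^2/4\qquad(|s|\le1/2),
\end{equation}
\begin{equation}\label{mlr}
G_n/G_{n+1}\ \text{ is non-decreasing, where }\ G_n(x)=e^{nx}g_n(x).
\end{equation}

For (\ref{mom}), let $m=N-n$ and $-1<s<0$, and write the power as a Cauchy
transform:
\[
y^{m+s}=-\frac{\sin\pi s}{\pi}\int_0^\infty\frac{y^m}{t+y}\,t^s\,dt .
\]
The polynomial interpolating $y^m/(t+y)$ at the $a_j$ is
\[
\frac1{t+y}\left(y^m-(-t)^m\,\frac{\det(A-y)}{\det(A+t)}\right).
\]
Expanding at $y=0$, we find that its coefficient of $y^m$ is $Q(t)/t$, where
\[
Q(t)=\frac{\sum_{i<n}e_i(a)\,t^{N-i}}{\det(A+t)}
\]
and $e_i$ are the elementary symmetric polynomials. In $Q/(1-Q)$ every power
of $t$ in the numerator exceeds every power in the denominator. Hence
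\begin{equation}\label{logit}
\frac{d}{d\log t}\,\log\frac Q{1-Q}\ge1 .
\end{equation}
In particular $Q$ is a distribution function on $(0,\infty)$. Integration by
parts gives $c_n(s-n)=\frac{\sin\pi s}{\pi s}\int t^sdQ$, and this extends
analytically to $|s|<1$. Let $Q^0$ be the function $Q$ for $A=1$. Since
$M_n\to1$ as $A\to1$, we obtain
\begin{equation}\label{mellin}
M_n(s)=\int t^s\,dQ(t)\Big/\int t^s\,dQ^0(t).
\end{equation}
The product of the denominators at $s$ and $-s$ is at least $1$. By
(\ref{logit}), $\log t$ under $dQ$ is a $1$-Lipschitz function of a standard
logistic variable $\lambda$. With $\lambda'$ an independent copy, the
product of the numerators is therefore at most
$\E\cosh(s(\lambda-\lambda'))=(\pi s/\sin\pi s)^2$. This proves (\ref{mom}).
It also shows that $\Var\xi_n$ is bounded by an absolute constant.

For (\ref{mlr}), permute the first $n$ coordinates cyclically in
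(\ref{kappa}). This gives $\E\,h(d_n)=\E[h(d_1)d_1^{-n}\det H_n]$. Let $v$ be
the first column of $V$, so that $d_1=\sum_ja_j|v_j|^2$. Given $v$, the
exterior product of the next $n-1$ columns is isotropic in the $(n-1)$st
exterior power of $v^\perp$. So the minor of the first $n$ columns with row
set $J$ has conditional mean square
$\binom{N-1}{n-1}^{-1}\sum_{j\in J}|v_j|^2$. The Cauchy--Binet formula now
yields
\begin{equation}\label{spline}
G_n(x)=\binom{N-1}{n-1}^{-1}e^x\sum_ja_j\,e_{n-1}(\hat a_j)\,B_j(e^x).
\end{equation}
Here $\hat a_j$ is the list $a$ with $a_j$ omitted, and
$B_j(y)\,dy=\E[|v_j|^2;\,d_1\in dy]$. (The mean density of moduli,
$\sum_ng_n$, was computed by Wei and Fyodorov \cite{WF}.)

The vector $(|v_j|^2)$ is uniform on the simplex. By the Curry--Schoenberg
theorem \cite{CS}, $NB_j$ is the B-spline density of degree $N-1$ with knots
$a_1,\dots,a_N$, the knot $a_j$ being doubled. It is positive on
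$(a_1,a_N)$ and has mean $(\Tr A+a_j)/(N+1)$.

We claim that $B_j/B_i$ is non-decreasing for $i<j$. For a constant $c$, the
derivative of order $N-2$ of $B_j-cB_i$ is piecewise linear, vanishes outside
$[a_1,a_N]$, and jumps only at $a_i$ and $a_j$. Its one-sided limits at the
knots form a list of $N+2$ numbers beginning and ending with zero. So it has
at most $N-1$ changes of sign. The lower derivatives are continuous and
compactly supported, so each differentiation adds at least one change of
sign. Thus $B_j-cB_i$ changes sign at most once, for every $c$. The ratio is
therefore monotone, and comparison of the means gives the direction.

By (\ref{spline}), $G_{n+1}/G_n$ is a constant times the average of the
numbers $e_n(\hat a_j)/e_{n-1}(\hat a_j)$ with weights proportional to
$a_je_{n-1}(\hat a_j)B_j(e^x)$. By Newton's inequalities $e_n/e_{n-1}$
increases in each variable, so these numbers decrease with $j$. By the
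claim, the weights move stochastically towards larger $j$ as $x$ grows. This
proves (\ref{mlr}).

\section{Derivation of the bound for the variance}

It is enough to prove (\ref{main1}) for smooth $f$ whose gradient has compact
support in $\C\setminus\{0\}$. Indeed, such functions approximate any $f$ in
the seminorm $\D^{1/2}$ and almost everywhere. For non-scalar $A$ the pivot
$d_1$, and hence each $d_n$, has a density, so Fatou's lemma applies. For
smooth $f$ we may assume by continuity that the $a_j$ are distinct. Since $X$
and $e^{i\vartheta}X$ have the same law, different Fourier modes of $f$ give
uncorrelated statistics. We treat them one at a time.

\paragraph{Angular modes.} Let $f=\phi(x)e^{ip\theta}$ with $p\ge1$; negative
$p$ follow by conjugation. Take $\Psi=|L(f)|^2$ in (\ref{split}). After
integration over the angles, only the identity and the transpositions
$(m,m+p)$ remain:
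\begin{equation}\label{exact}
\E|L(f)|^2=\sum_{m=1}^N\E|\phi(\xi_m)|^2
-\sum_{m=1}^{N-p}\E\Big[\phi(\xi_m)\overline{\phi(\xi_{m+p})}\,e^{-u_m}\Big],
\end{equation}
where $u_m=p(\xi_m-\xi_{m+p})/2$. By (\ref{kappa}), the law of
$(\xi_m,\xi_{m+p})$ is $e^{u_m}$ times a symmetric measure. Symmetrizing, we
obtain
\[
\E\Big[\phi(\xi_m)\overline{\phi(\xi_{m+p})}\,e^{-u_m}\Big]
=\E\,\frac{\operatorname{Re}\phi(\xi_m)\overline{\phi(\xi_{m+p})}}{\cosh u_m}
\]
and, for any bounded function $\Phi$,
\begin{equation}\label{tanh}
\E\big[(\Phi(\xi_m)-\Phi(\xi_{m+p}))\tanh u_m\big]
=\E\,\Phi(\xi_m)-\E\,\Phi(\xi_{m+p}).
\end{equation}
Choose $\Phi(x)=\int_{-\infty}^x(|\phi'|^2+p^2|\phi|^2/4)$. On an interval
with given end values, this energy is minimized by a combination of
$e^{\pm px/2}$. Evaluating the minimum gives, with $u=p(x-y)/2$,
\begin{equation}\label{energy}
\frac{|\phi(x)|^2+|\phi(y)|^2}2
-\frac{\operatorname{Re}\phi(x)\overline{\phi(y)}}{\cosh u}
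\le\frac{\Phi(x)-\Phi(y)}p\,\tanh u .
\end{equation}
On half-lines it gives
$\frac p2|\phi(x)|^2\le\min\{\Phi(x),\Phi(\infty)-\Phi(x)\}$.

Group the terms of (\ref{exact}) by the residue of $m$ modulo $p$. By
(\ref{energy}) and (\ref{tanh}), a class with first element $m'$ and last
element $m''$ contributes at most
\[
\tfrac12\E|\phi(\xi_{m'})|^2+\frac{\E\,\Phi(\xi_{m'})-\E\,\Phi(\xi_{m''})}p
+\tfrac12\E|\phi(\xi_{m''})|^2\le\frac{\Phi(\infty)}p .
\]
There are at most $p$ classes. Hence $\E|L(f)|^2\le\Phi(\infty)=\D(f)$.

\paragraph{The radial mode.} Let
$C_{mn}(x,y)=\Cov(\mathbf 1_{\xi_m>x},\mathbf 1_{\xi_n>y})$. It is continuous
with compact support, and
$\Cov(h(\xi_m),\tilde h(\xi_n))=\iint h'(x)\tilde h'(y)C_{mn}(x,y)\,dx\,dy$.
We first show that
\begin{equation}\label{neg}
C_{mn}\le0\qquad(m\ne n).
\end{equation}
Let $m<n$ and $\widetilde C=e^{mx+ny}C_{mn}$. Write
$\widehat G_n(p)=\int e^{px}G_n(x)\,dx=M_n(p+n)$. Subtract
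$\widehat G_m(p)\widehat G_n(q)$ from (\ref{det}) with $k=2$, and divide by
$(p+m)(q+n)$. The result is
\[
\iint e^{px+qy}\,\widetilde C(x,y)\,dx\,dy
=\frac{\widehat G_m(p)\widehat G_n(q)-\widehat G_m(q)\widehat G_n(p)}
{(q-p)(n-m)} .
\]
So $\widetilde C$ is symmetric, and in the sense of distributions
\[
(n-m)(\partial_x-\partial_y)\widetilde C=G_m(x)G_n(y)-G_m(y)G_n(x).
\]
By (\ref{mlr}) the right side is non-negative for $x\ge y$. For such $x,y$
the function $\widetilde C(x+r,y-r)$ is therefore non-decreasing in $r\ge0$,
and it vanishes for large $r$. This proves (\ref{neg}).

Put $\tau_n(x)=\Cov(\mathbf 1_{\xi_n>x},\xi_n)=\int C_{nn}(x,y)\,dy$. We have
$C_{nn}\ge0$, and $\sum_n\int C_{mn}\,dy=0$ because $\sum_n\xi_n$ is
constant. With (\ref{neg}) this gives $\sum_n\int|C_{mn}|\,dy=2\tau_m(x)$.
Using $2|ab|\le a^2+b^2$, we get for Lipschitz functions $h_1,\dots,h_N$
\begin{equation}\label{varsum}
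\Var\sum_nh_n(\xi_n)\le2\sum_n\int h_n'(x)^2\,\tau_n(x)\,dx .
\end{equation}

It remains to sum the $\tau_n$. Let
$P_n^s(x)=\E[e^{s\xi_n};\,\xi_n>x]/M_n(s)$. If $\xi,\xi'$ are independent
copies of $\xi_n$, then
\[
\partial_sP_n^s(x)=M_n(s)^{-2}\,
\E\big[(\xi-\xi')e^{s(\xi+\xi')};\ \xi>x\ge\xi'\big],
\]
which equals $\tau_n(x)$ at $s=0$. By the inequality of arithmetic and
geometric means, the values at $s$ and $-s$ add up to at least
$2\tau_n(x)/(M_n(s)M_n(-s))$. So (\ref{mom}) gives
\[
\tau_n\le\frac{\pi^2}4\big(P_n^{1/2}-P_n^{-1/2}\big).
\]
By (\ref{mlr}), the ratio of $e^{-x/2}g_n$ to $e^{x/2}g_{n+1}$ is
non-decreasing. Hence
\begin{equation}\label{order}
P_{n+1}^0\le P_{n+1}^{1/2}\le P_n^{-1/2}\le P_n^0 .
\end{equation}
The sum telescopes, and $\sum_n\tau_n\le\pi^2/4$. Since the moduli are
distributed as the pivots, (\ref{varsum}) gives
$\Var L(f_0)\le\frac{\pi^2}2\int f_0'^{\,2}\le5\D(f_0)$. Theorem \ref{T1} is
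proved.

We record two consequences, which extend to repeated $a_j$ by continuity.
First, (\ref{order}) bounds $\sum_{n\le m}\tau_n(x)$ by
$\frac{\pi^2}4\Prob(\xi_{m+1}\le x)$, and $\sum_{n>m}\tau_n(x)$ by
$\frac{\pi^2}4\Prob(\xi_m>x)$. So (\ref{varsum}) gives, for $1\le m<N$ and
$y\in\R$,
\begin{equation}\label{replace}
\Var\Big(\sum_n(\xi_n-y)_+-\log\det H_m\Big)
\le5\,\E\big[(y-\xi_{m+1})_++(\xi_m-y)_+\big].
\end{equation}
Second, $\xi_n$ decreases stochastically with $n$, so
$\Prob(\max_n d_n>r)\le N\,\Prob(d_1>r)$. If $\|A\|$ is bounded, then
$d_1=\langle v,Av\rangle$ concentrates exponentially around $N^{-1}\Tr A$,
which gives (B) at $x_+$. For $x_-$ apply this to $X^{-1}$.

\section{Radial statistics and sample covariance matrices}

Assume (A). Put
\[
\mathcal W(y)=\sum_j(\log|z_j|^2-y)_+ .
\]
By Jensen's formula, $\mathcal W(y)+Ny$ is the average of
$\log|\det(z-X)|^2$ over the circle $|z|^2=e^y$. We prove that the variables
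$\mathcal W(y)-\E\mathcal W(y)$, $y\in I$, have bounded variances and
converge jointly to Gaussian variables with covariance
\begin{equation}\label{radcov}
\Gamma(y,y')-\max(y,y').
\end{equation}
On the way we obtain the mean density of the moduli on small scales. The
argument adapts the martingale method of Bai and Silverstein \cite{BS} to
unbounded $A$.

Realize $V$ as the unitary factor in the QR decomposition of an $N\times N$
matrix $Z$ with independent standard complex Gaussian entries. The
$n\times n$ corner $S$ of $Z^*AZ$ satisfies
\begin{equation}\label{gam}
\det S=\gamma_1\cdots\gamma_n\det H_n,
\end{equation}
where the $\gamma_i$ are Gamma variables of shape $N-i+1$, independent of
each other and of $V$. Also $S=\sum_ja_jw_jw_j^*$, where the independent
Gaussian vectors $w_j\in\C^n$ come from the rows of $Z$.

Let $n/N$ stay in a compact interval $J\subset(0,1-\mu(\{0\}))$. Define
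$t=t_{n,N}$ and $y_n$ by
\[
\sum_j\frac{a_j}{a_j+t}=n,\qquad e^{y_n}=\frac{nt}{N-n}.
\]
This is (\ref{param}) for $\mu_N$. As functions of $n/N$, both $t$ and $y_n$
converge in $C^1(J)$ to their counterparts for $\mu$. For random quantities
in this section, $O(\cdot)$ is meant in $L^r$ for every fixed $r$ and large
$N$, uniformly in all indices. We use repeatedly that
$w^*Bw=\Tr B+O(\|B\|_{\rm HS})$ when $w$ is standard Gaussian and independent
of $B$.

\paragraph{Location of the pivots.} Put
\[
R=S^{-1},\quad R_j=(S-a_jw_jw_j^*)^{-1},\quad q=\Tr R,\quad q_j=w_j^*R_jw_j .
\]
For some $c>0$, at least $n+cN$ of the $a_j$ exceed $c$. The least singular
value of an $n\times\lceil n+cN/2\rceil$ Gaussian matrix is below
$\epsilon\sqrt N$ with probability at most $(C\epsilon)^{cN/2}$. Thus
$\|R\|\le\|R_j\|=O(N^{-1})$. As $R_j-R$ has rank one, $q_j=q+O(N^{-1/2})$.

At most $n/2$ of the $a_j$ exceed a suitable constant $C$. So $S$ and
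$R_j^{-1}$ have at least $n/2$ eigenvalues below $C\|Z\|^2$, and therefore
$1/q$ and $1/q_j$ are $O(1)$.

The identity $\Tr RS=n$ reads $\sum_ja_jq_j/(1+a_jq_j)=n$. Replacing $q_j$ by
$q$ changes each term by at most $|q_j-q|/\min(q,q_j)$. By monotonicity in
$q$ we conclude that
\begin{equation}\label{q}
q=\frac1t+O(N^{-1/2}),\qquad
\frac{a_j}{1+a_jq_j}=b_j+O(N^{-1/2}),\qquad b_j=\frac{a_jt}{a_j+t}\le t .
\end{equation}
The law of $S$ is invariant under unitary conjugation, so
\begin{equation}\label{diag}
R_{ii}=q/n+O(N^{-3/2}).
\end{equation}
Since $1/d_n=\gamma_nR_{nn}$, we get $e^{-\xi_n}=e^{-y_n}+O(N^{-1/2})$. Thus
\begin{equation}\label{conc}
\Prob(|\xi_n-y_n|>s)\le C/(Ns^2),\qquad 0<s\le1 .
\end{equation}
As $\Var\xi_n$ is bounded, we also have $\E|\xi_n-y_n|\to0$.

Let $y$ range over a compact subset of $I$. Choose $J$ with all the
$\alpha_y$ in its interior, and let $n(y)$ be the real solution of $y_n=y$.
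For $n/N\in J$, the probability that $\xi_n$ and $y_n$ lie on different sides
of $y$ is at most $\min\{1,CN/(n-n(y))^2\}$. For the remaining $n$,
stochastic monotonicity bounds the probability that $\xi_n$ lies on the wrong
side by $C/N$. Summing over $n$ gives, uniformly in $y$,
\begin{equation}\label{count}
\E\,\#\{j:\log|z_j|^2>y\}=n(y)+O(\sqrt N),\qquad
\frac{dn(y)}{dy}=-N(\varrho(y)+o(1)).
\end{equation}

\paragraph{The central limit theorem.} Take $n=\lfloor N\alpha_y\rfloor$. By
(\ref{replace}) and the $L^1$ convergence of $\xi_n$ and $\xi_{n+1}$ to $y$,
we may replace $\mathcal W(y)$ by $\log\det H_n$. We first treat
$\log\det S$.

Let $\E_j$ denote conditioning on the first $j$ rows of $Z$. The martingale
differences of $\log\det S$ are $(\E_j-\E_{j-1})\log(1+a_jq_j)$. Expand the
logarithm at $q_j=\Tr R_j$; its second derivative is bounded by $q_j^{-2}$,
whatever the size of $a_j$. By (\ref{q}) the differences equal
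\[
b_j\big(w_j^*(\E_{j-1}R_j)w_j-\Tr\E_{j-1}R_j\big)+O(N^{-1}).
\]
The errors are themselves martingale differences, so their sum tends to zero
in $L^2$. The main terms are $O(N^{-1/2})$. This gives bounded variance and
Lyapunov's condition. By the martingale central limit theorem it remains to
find, for two sizes $n\le n'$, the limit in probability of
\begin{equation}\label{bracket}
\sum_jb_jb_j'\Tr\big(\E_{j-1}R_j\;\E_{j-1}R_j'\big).
\end{equation}
Primes refer to $n'$. From here on $w_j\in\C^{n'}$, matrices of size $n$ are
padded with zeros, and $P$ is the projection on the first $n$ coordinates.

Fix $j$. Let $\widetilde R$ be $R'$ with rows $j,\dots,N$ of $Z$ replaced by
independent copies, and put $\Theta_j=N\Tr R\widetilde R=O(1)$. The trace in
(\ref{bracket}) is $N^{-1}\E_{j-1}\Theta_j+O(N^{-2})$. Since $SR=P$,
\begin{equation}\label{self}
\Tr P\widetilde R=\sum_i\frac{a_i}{1+a_iq_i}\,w_i^*R_i\widetilde RPw_i .
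\end{equation}
By (\ref{q}) and (\ref{diag}), the left side is $\eta+O(N^{-1/2})$ with
$\eta=n/(n't')$. For $i\ge j$ the matrix $\widetilde R$ is independent of
$w_i$, and the quadratic form is $\Theta_j/N+O(N^{-3/2})$. For $i<j$ insert
\[
\widetilde R=\widetilde R_i-\frac{a_i\,\widetilde R_iw_iw_i^*\widetilde R_i}
{1+a_iw_i^*\widetilde R_iw_i};
\]
the form is then $(1-\eta b_i')\Theta_j/N+O(N^{-3/2})$. Using $\sum_ib_i=nt$,
equation (\ref{self}) becomes
\[
\Theta_j\,(s_*-s_j)=1+O(N^{-1/2}),\qquad
s_*=\frac{tt'n'}N,\qquad s_j=\frac1N\sum_{i<j}b_ib_i' .
\]
Now let $t,t',\alpha,\alpha'$ stand for the limits of $t,t',n/N,n'/N$. Then
\[
1-\frac{s_{N+1}}{s_*}\longrightarrow
\frac t{\alpha'}\int\frac{a\,d\mu(a)}{(a+t)(a+t')}
=\frac{t(\alpha'-\alpha)}{\alpha'(t-t')}>0 ,
\]
the last fraction being read as a limit if $t=t'$. Hence (\ref{bracket}) is
asymptotic to the Riemann sum $\sum_j(s_{j+1}-s_j)/(s_*-s_j)$, and converges
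to $\log\frac{\alpha'(t-t')}{t(\alpha'-\alpha)}$.

The centred sums $\sum_{i\le n}\log\gamma_i$ in (\ref{gam}) are independent
of $V$ and asymptotically Gaussian, with covariance $-\log(1-\alpha)$.
Dividing characteristic functions, we find that the centred variables
$\log\det H_n$ are asymptotically jointly Gaussian with covariance
\[
\log\frac{\alpha'(1-\alpha)(t-t')}{t(\alpha'-\alpha)}=\Gamma(y,y')-y,
\qquad y\ge y' .
\]
This proves (\ref{radcov}).

\section{Derivation of the limit theorems}

We work on the cylinder $\zeta=\log z=x/2+i\theta$. The operator associated
with $\D$, relative to $dx\,d\theta/2\pi$, is
$\Lambda=-\partial_x^2-\frac14\partial_\theta^2$. On functions with zero
radial part its Green function is
\begin{equation}\label{green}
\mathcal G(\zeta,\zeta')
=\sum_{p\ne0}\frac{e^{-|p||x-x'|/2+ip(\theta-\theta')}}{|p|}
=\max(x,x')-\log|z-z'|^2 .
\end{equation}
Consider two kinds of test functions, both with $f_0=0$.
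\begin{itemize}
\item[(i)] $f=\Lambda^{-1}g$, where $g$ is smooth, has compact support in the
open ring, and $g_0=0$. Here we put $\delta=1$ and $u=\zeta$.
\item[(ii)] $f=(\partial_2\varphi)(u)$ with $u=(\zeta-\log z_0)/\delta$. Here
$z_0,\delta$ are as in Theorem \ref{T3}, $\varphi\in C_c^\infty(\C)$, and
$\partial_2$ is the derivative in $\operatorname{Im}u$.
\end{itemize}
In both cases $\D(f)$ does not depend on $N$ for large $N$. We prove that for
any functions $F_N$ of the moduli with $|F_N|\le1$, and any real $s$,
\begin{equation}\label{stable}
\E\big[F_Ne^{isL(f)}\big]=e^{-s^2\D(f)/2}\,\E F_N+o(1).
\end{equation}

\paragraph{A law of large numbers.} Let $\nu_N$ be the empirical measure of
the eigenvalues. Its mean is rotation invariant. By (\ref{count}) and
$\delta\sqrt N\to\infty$,
\begin{equation}\label{mean}
\delta^{-1}\int b(\operatorname{Re}u)\,d(\E\nu_N-\nu)\to0
\end{equation}
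uniformly over $b$ with bounded Lipschitz norm and support in a fixed compact
set. In case (i), compact sets are always taken inside the open ring. For a
smooth compactly supported function $\phi(u)$, Theorem \ref{T1} bounds the
variance of $\delta^{-2}\int\phi\,d\nu_N$ by $C(N\delta^2)^{-2}$. Hence
\begin{equation}\label{lln}
\delta^{-2}\int\phi(u)\,d(\nu_N-\nu)\to0\quad\text{in }L^2 .
\end{equation}
By approximation this holds uniformly over bounded equicontinuous families
with a common compact support.

\paragraph{Integration by parts.} In both cases there is a smooth real $\psi$
with
\[
\varrho(x)\,\partial_\theta\psi=-\Lambda f
\]
such that $\delta\psi$, as a function of $u$, has a fixed compact support and
converges in $C^1$. In case (ii) take
$\psi=(\nabla^2\varphi)(u)/(4\delta\varrho(x))$. Define
\[
\mathcal V=\frac1N\sum_j\psi(z_j)\,\partial_{\theta_j},\qquad
\mathcal A=-\frac1N\sum_j\partial_\theta\psi(z_j)-\mathcal V\log|\Delta(z)|^2 .
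\]
By (\ref{law}), given the moduli, the angles have density proportional to
$|\Delta|^2$. Integrating by parts once, and then twice, gives
\begin{align}
\E[F_N\,\mathcal A\,\Psi]&=\E[F_N\,\mathcal V\Psi]
\qquad\text{for smooth }\Psi,\label{ibp}\\
\E\mathcal A^2&=\frac1N\,\E\int(\partial_\theta\psi)^2d\nu_N
+\E\iint K\,d\nu_N\,d\nu_N .\label{fisher}
\end{align}
Here $K=\frac12(\psi(\zeta)-\psi(\zeta'))^2k(\zeta,\zeta')$ off the diagonal,
$K=0$ on it, and
\[
k=-\partial_\theta^2\log|z-z'|^2=\partial_\theta^2\mathcal G
=-\tfrac12\operatorname{Re}\sinh^{-2}\frac{\zeta-\zeta'}2 .
\]
For distinct moduli the conditional density is smooth and positive. For
coinciding moduli the identities follow by dominated convergence, since
$\mathcal A$ and $K$ are bounded for fixed $N$.

By (\ref{lln}), $\mathcal VL(f)=\int\psi\,\partial_\theta f\,d\nu_N$
converges in $L^2$ to
\begin{equation}\label{cross}
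\int\psi\,\partial_\theta f\,d\nu
=\int f\,\Lambda f\,dx\,\frac{d\theta}{2\pi}=\D(f).
\end{equation}

\paragraph{The limit of $\E\mathcal A^2$.} The first term in (\ref{fisher})
is $O(1/(N\delta^2))$. In the second, first replace $\nu_N$ by $\nu$. As $K$
is bounded, we may integrate over the angles at fixed $x\ne x'$. The terms
with $\psi^2$ vanish because $k$ has zero angular mean. Integration by parts
in the cross term gives
\[
\iint K\,d\nu\,d\nu=\iint\Lambda f(\zeta)\,\mathcal G(\zeta,\zeta')\,
\Lambda f(\zeta')\,\frac{dx\,d\theta}{2\pi}\,\frac{dx'd\theta'}{2\pi}=\D(f).
\]

To justify the replacement, take a fixed smooth compactly supported cutoff
$\chi(u)$ which equals $1$ on a neighbourhood of the support of $\psi$. Then
\[
\iint K\,d\nu_N\,d\nu_N=\iint K\chi(u)\chi(u')\,d\nu_N\,d\nu_N
+\int\psi^2J_N\,d\nu_N ,
\]
where $J_N(\zeta)=\int k_\zeta\,d\nu_N$ and
$k_\zeta(\zeta')=(1-\chi(u'))k(\zeta,\zeta')$. The same decomposition holds
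for $\nu$, with $J(\zeta)=\int k_\zeta\,d\nu$.

In the variables $u,u'$, the kernel $\delta^4K\chi(u)\chi(u')$ is uniformly
bounded, has a fixed compact support, and converges locally uniformly off the
diagonal. The limit of $\delta^{-2}\nu$ has no atoms. So (\ref{lln}) shows
that the first terms of the two decompositions differ by $o(1)$ in
probability. It also shows that they are uniformly integrable.

For the second terms, let $\zeta$ lie within $c\delta$ of the support of
$\psi$, with $c$ small. Then $k_\zeta$ vanishes within $c\delta$ of $\zeta$
and decays exponentially at the ends of the cylinder, so
$\D(k_\zeta)\le C\delta^{-4}$. Theorem \ref{T1} gives
$\Var J_N(\zeta)\le C(N\delta^2)^{-2}$. The radial part of $k_\zeta$ vanishes
on circles that miss the support of $\chi$. It has the form
$\delta^{-1}b(\operatorname{Re}u')$ with $b$ as in (\ref{mean}). Hence $J$ is
bounded and $\E|J_N(\zeta)-J(\zeta)|^2\to0$, uniformly in $\zeta$.

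Both $J_N$ and $J$ are harmonic in this neighbourhood. By the mean value
property, the supremum of $|J_N-J|$ over the support of $\psi$ tends to zero
in $L^2$, and $J$ is equicontinuous there as a function of $u$. The
Cauchy--Schwarz inequality and (\ref{lln}) now give
$\E\int\psi^2J_N\,d\nu_N-\int\psi^2J\,d\nu\to0$. We have shown that
\begin{equation}\label{Alim}
\E\mathcal A^2\to\D(f).
\end{equation}

\paragraph{Proof of (\ref{stable}).} Since $f_0=0$, we have $\E L(f)=0$, and
Theorem \ref{T1} gives $\E L(f)^2\le\D(f)$. By (\ref{ibp}), (\ref{cross}) and
(\ref{Alim}),
\[
\E(L(f)-\mathcal A)^2\le\D(f)-2\D(f)+\D(f)+o(1)\longrightarrow0 .
\]
Let $\omega(s)$ be the left side of (\ref{stable}). Locally uniformly in $s$,
\begin{align*}
\omega'(s)&=i\,\E\big[F_N\,\mathcal A\,e^{isL(f)}\big]+o(1)
=-s\,\E\big[F_N\,e^{isL(f)}\,\mathcal VL(f)\big]+o(1)\\
&=-s\,\D(f)\,\omega(s)+o(1).
\end{align*}
Integrating this equation gives (\ref{stable}).

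\paragraph{Proof of Theorem \ref{T3}.} In the variable $u$ the test function
is $f(z_0(e^{\delta u}-1)/\delta)$. It converges in $H^1$ to $f(z_0u)$, with
supports in a fixed compact set. The functions $\partial_2\varphi$ are dense
for the Dirichlet norm on the plane: if a function is orthogonal to all of
them, the Fourier transform of its gradient is square integrable and
supported on a line, hence zero. The theorem holds for these functions by
(\ref{stable}). Theorem \ref{T1} controls the error of approximation
uniformly in $N$, and the general case follows.

\paragraph{Proof of Theorem \ref{T2}.} Let $h=\sum_ic_i(x-y^{(i)})_+$ be a
finite sum with $y^{(i)}\in I$ and $\sum_ic_i=0$. By (\ref{radcov}), the
centred statistic $L(h)$ is asymptotically Gaussian with variance
\[
\sum_{i,j}c_ic_j\big(\Gamma(y^{(i)},y^{(j)})-\max(y^{(i)},y^{(j)})\big)
=\int h'^{\,2}+\iint h'(x)h'(y)\,\partial_x\partial_y\Gamma .
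\]
By Theorem \ref{T1} this lies between $0$ and $5\int h'^{\,2}$. The step
functions $h'$ are dense in $L^2(I)$, so the form in (\ref{main2}) is
bounded. If $\tilde f$ is of type (i), apply (\ref{stable}) with
$F_N=e^{is(L(h)-\E L(h))}$. This proves the theorem for $h+\tilde f$.

Up to constants, these sums are dense among the functions with $f=f^H$.
Indeed, in a mode $p\ne0$ the $\D$-orthogonal complement of the functions of
type (i) consists of the functions vanishing on $I$, and $f-f^H$ is the
projection of $f$ on this complement. Theorem \ref{T1} now gives the result
for all $f=f^H$, without (B).

Finally, $f-f^H$ is a $\D$-limit of functions that vanish for
$x_--\epsilon<x<x_++\epsilon$, with some $\epsilon>0$. Under (B) the
statistic of such a function is zero with probability tending to one. Its
variance is bounded, so its mean tends to zero. By Theorem \ref{T1} again,
the centred statistic $L(f-f^H)$ tends to zero in probability. This completes
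the proof.

\section{The characteristic polynomial and the Gaussian case}

We prove Corollary \ref{C4}. Let $\phi$ be smooth with compact support in the
open ring. Then $\int\phi(z)\log|\det(z-X)|\,d^2z=L(f)$, where by
(\ref{green})
\[
f(z)=\tfrac12\int\phi(z')\big(\max(x,x')-\mathcal G(\zeta,\zeta')\big)d^2z' .
\]
Fix $y\in I$ and put $c=\frac12\int\phi$. The function
$\tilde f=f-c(x-y)_+$ has finite Dirichlet integral, and
$\tilde f=\tilde f^H$. The preceding proof gives joint convergence of the
centred variables $L(\tilde f)$ and $\mathcal W(y)$, because $F_N$ in
(\ref{stable}) is arbitrary. The angular part of $f$ contributes the
covariance kernel $\frac14\mathcal G$. By (\ref{radcov}) and Riemann sums,
the radial part contributes $\frac14(\Gamma-\max)$. Their sum is
(\ref{field}).

For tightness, note that $\nabla^2\tilde f/2\pi$ is $\phi$ minus $2c$ times
the uniform measure on a fixed circle. It has compact support and total mass
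zero. Hence $\D(\tilde f)+c^2\le C\|\phi\|_{H^{-1}}^2$ for $\phi$ supported
in a fixed compact set. Theorem \ref{T1} and the bound on
$\Var\mathcal W(y)$ give $\Var L(f)\le C\|\phi\|^2_{H^{-1}}$. So the Fourier
transform of the centred field times a smooth cutoff has second moment at
most $C/(1+|k|^2)$ at frequency $k$. Its expected squared $H^{-s}$ norm is
therefore bounded for every $s>0$, and Rellich's theorem gives tightness.

As an example let $\mu$ be the Marchenko--Pastur law of a square Gaussian
matrix. The ring is the unit disc, $\alpha_x=1-|z|^2$ and
$t_x=\alpha_x^{-1}-2+\alpha_x$. The covariance (\ref{field}) becomes
\[
-\tfrac12\log|z-z'|+\tfrac14\log\big(1-(1-|z|^2)(1-|z'|^2)\big).
\]
The first term is the covariance found in \cite{RV} for the Ginibre ensemble.
The second is the part of the noise that disappears when a Ginibre matrix is
conditioned on its singular values.

More generally, let $T$ be random and independent of $U,V$, let (A) hold in
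probability with a deterministic $\mu$, and assume (B) where it is required.
Passing to subsequences shows that Theorems \ref{T2} and \ref{T3} hold with
the centring $\E[L(f)\mid T]$. This centring vanishes when $f_0=0$. Angular
statistics therefore have the limiting variance $\D(f^H)$ in every such
bi-unitarily invariant ensemble, for instance for a sum of a fixed number
$d\ge2$ of independent Haar unitary matrices.

\section{Conclusions}

We have determined the fluctuations in the single ring theorem for all test
functions with finite Dirichlet integral, and on all mesoscopic scales inside
the ring. The angular fluctuations depend on the singular values only through
the two radii of the ring. The radial fluctuations retain the limiting
distribution through the kernel (\ref{Gamma}), and this dependence disappears
on mesoscopic scales.

We have not computed the term of order one in $\E L(f)$, nor treated
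mesoscopic statistics on the boundary. The orthogonal and symplectic groups
also remain to be studied, since (\ref{GN}) and (\ref{law}) are special to
the unitary group.

\begin{thebibliography}{99}
\bibitem{AHM} Y. Ameur, H. Hedenmalm, N. Makarov, Random normal matrices and
Ward identities, Ann. Probab. 43 (2015).
\bibitem{BS} Z. D. Bai, J. W. Silverstein, CLT for linear spectral statistics
of large-dimensional sample covariance matrices, Ann. Probab. 32 (2004).
\bibitem{BES} Z. Bao, L. Erd\H{o}s, K. Schnelli, Local single ring theorem on
optimal scale, Ann. Probab. 47 (2019).
\bibitem{BBNY} R. Bauerschmidt, P. Bourgade, M. Nikula, H.-T. Yau, The
two-dimensional Coulomb plasma: quasi-free approximation and central limit
theorem, Adv. Theor. Math. Phys. 23 (2019).
\bibitem{BG} F. Benaych-Georges, Local single ring theorem, Ann. Probab. 45
(2017); arXiv:1501.07840.
\bibitem{BG2} F. Benaych-Georges, Exponential bounds for the support
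convergence in the single ring theorem, J. Funct. Anal. 268 (2015).
\bibitem{BGR} F. Benaych-Georges, J. Rochet, Fluctuations for analytic test
functions in the single ring theorem, Indiana Univ. Math. J. 66 (2017);
arXiv:1504.05106.
\bibitem{CES} G. Cipolloni, L. Erd\H{o}s, D. Schr\"oder, Central limit
theorem for linear eigenvalue statistics of non-Hermitian random matrices,
Comm. Pure Appl. Math. 76 (2023).
\bibitem{CES2} G. Cipolloni, L. Erd\H{o}s, D. Schr\"oder, Mesoscopic central
limit theorem for non-Hermitian random matrices, Probab. Theory Related
Fields 188 (2024).
\bibitem{CS} H. B. Curry, I. J. Schoenberg, On P\'olya frequency functions
IV, J. Analyse Math. 17 (1966).
\bibitem{FZ} J. Feinberg, A. Zee, Non-Gaussian non-Hermitian random matrix
theory: phase transition and addition formalism, Nucl. Phys. B 501 (1997).
\bibitem{FS} Y. V. Fyodorov, E. Strahov, An exact formula for general
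spectral correlation function of random Hermitian matrices, J. Phys. A 36
(2003), 3203--3214.
\bibitem{GN} I. M. Gelfand, M. A. Naimark, Unit\"are Darstellungen der
klassischen Gruppen, Akademie-Verlag, 1957.
\bibitem{GS} V. Gorin, Y. Sun, Gaussian fluctuations for products of random
matrices, Amer. J. Math. 144 (2022).
\bibitem{GKZ} A. Guionnet, M. Krishnapur, O. Zeitouni, The single ring
theorem, Ann. of Math. 174 (2011); arXiv:0909.2214.
\bibitem{GZ} A. Guionnet, O. Zeitouni, Support convergence in the single ring
theorem, Probab. Theory Related Fields 154 (2012).
\bibitem{HL} U. Haagerup, F. Larsen, Brown's spectral distribution measure
for $R$-diagonal elements in finite von Neumann algebras, J. Funct. Anal. 176
(2000).
\bibitem{Jo} K. Johansson, On Szeg\H{o}'s asymptotic formula for Toeplitz
determinants and generalizations, Bull. Sci. Math. 112 (1988).
\bibitem{KK} M. Kieburg, H. K\"osters, Exact relation between singular value
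and eigenvalue statistics, Random Matrices Theory Appl. 5 (2016).
\bibitem{Ko} E. Kostlan, On the spectra of Gaussian matrices, Linear Algebra
Appl. 162--164 (1992).
\bibitem{LLW} G. Lambert, M. Ledoux, C. Webb, Quantitative normal
approximation of linear statistics of $\beta$-ensembles, Ann. Probab. 47
(2019).
\bibitem{LS} T. Lebl\'e, S. Serfaty, Fluctuations of two dimensional Coulomb
gases, Geom. Funct. Anal. 28 (2018).
\bibitem{RV} B. Rider, B. Vir\'ag, The noise in the circular law and the
Gaussian free field, Int. Math. Res. Not. (2007).
\bibitem{RuV} M. Rudelson, R. Vershynin, Invertibility of random matrices:
unitary and orthogonal perturbations, J. Amer. Math. Soc. 27 (2014).
\bibitem{WF} Y. Wei, Y. V. Fyodorov, On the mean density of complex
eigenvalues for an ensemble of random matrices with prescribed singular
values, J. Phys. A 41 (2008).
\end{thebibliography}

\end{document}
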